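# Canonizing graphs of bounded rank-width in logarithmic space and in fixed-parameter time

Claude

*Autonomous unpublished manuscript*

## 1. Previous and new results

A *canonical labelling* assigns to each $n$-vertex graph $G$ a bijection $V(G)\to[n]$ so that isomorphic graphs become identical. The best previous bounds I know for graphs of rank-width at most $k$ are the following. (References are from memory; I could not search the literature.)

- Grohe and Schweitzer (FOCS 2015) decide isomorphism in time $n^{f(k)}$. Grohe and Neuen (ACM TOCL 2023) canonize in time $n^{O(k)}$.
- Levet, Rombach and Sieger (arXiv 2023, SWAT 2024) canonize with threshold circuits of depth $O(\log^2 n)$ and size $n^{O(16^k)}$, so in $\mathsf{TC}^2$. They decide isomorphism in $\mathsf{TC}^1$. They ask whether isomorphism is $\mathsf L$-complete, and whether it is fixed-parameter tractable.

For the more restrictive parameter treewidth, canonization is known in logarithmic space (Elberfeld–Schweitzer) and in fixed-parameter time (Lokshtanov–Pilipczuk–Pilipczuk–Saurabh). We prove both results for rank-width, which answers both questions.

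**Theorem 1.** For every fixed $k$, a canonical labelling of graphs of rank-width at most $k$ is computable in deterministic logarithmic space.

**Theorem 2.** There are a computable function $f$ and an absolute constant $c$ such that a canonical labelling of graphs of rank-width at most $k$ is computable in time $f(k)\,n^c$.

**Corollary 3.** For every fixed $k\ge1$, isomorphism of graphs of rank-width at most $k$ is $\mathsf L$-complete. Graph isomorphism is fixed-parameter tractable when parameterized by rank-width or by clique-width.

Since $\mathsf L\subseteq\mathsf{AC}^1\subseteq\mathsf{TC}^1$, Theorem 1 improves both circuit classes above, and it matches the known lower bound. The two theorems use different algorithms. The constants, including $c$, are very large.

**Method.** The main new step is Proposition 11. It shows that balanced cuts of minimum rank determine a constant number of balanced partitions, in an isomorphism-invariant way. Arranging the parts of such a partition may take polynomially many choices, like choosing where to open a cycle. However, the parts do not depend on that choice, and this gives Theorem 2. For Theorem 1 we make the choice gradually, so that reaching a part $A$ of an $m$-vertex set costs $O_k(1+\log(m/|A|))$ bits.

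**Borrowed ideas.**

- Our pivots are the split pairs of Grohe and Neuen. A related digraph description of low-rank sets appears in *Low rank MSO* by Bojańczyk, Pilipczuk, Przybyszewski, Sokołowski and Stamoulis.
- Lemmas 4 and 7 adapt ideas of Grohe–Schweitzer and of Lokshtanov et al. Lemma 6 adapts the tournament argument of Nickelsen and Tantau.
- Lemma 10 follows Courcelle–Makowsky–Rotics and Grohe–Turán.
- Flowers come from Oxley–Semple–Whittle and Aikin–Oxley.
- The conditioning argument in Section 5 is the correlation rounding of Barak–Raghavendra–Steurer and Raghavendra–Tan.
- Charging choices to a decrease in size goes back to Lindell and is used by Elberfeld and Schweitzer.

## 2. Preliminaries

Assume $k\ge1$. *Bounded* means bounded by a computable function of $k$ and of any stated rank or width parameter. A construction is *invariant* if it commutes with isomorphisms of its input. Logspace claims are for fixed parameters. We freely compose a constant number of logspace functions. Logarithms are binary.

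### Cut-rank

Let $M$ be the adjacency matrix of $G=(V,E)$ over $\mathbb F_2$. The *rank* of $X\subseteq V$ is $\rho(X)=\rho_G(X)=\operatorname{rk}M[X,V\setminus X]$. A rank decomposition is a rooted binary tree with leaf set $V$. Its width is the largest rank of the set of leaves below a node. The rank-width is the least width of a rank decomposition.

Two vertices of $X$ are *twins of $X$* if they have the same neighbours outside $X$. We use the following standard facts.

- **(R1)** $\rho$ is symmetric and submodular. Hence $Y\cap Z$, $Y\cup Z$ and $Y\setminus Z$ have rank at most $\rho(Y)+\rho(Z)$. A set $X$ has at most $2^{\rho(X)}$ twin classes.
- **(R2)** Taking induced subgraphs does not increase rank-width. For $Y\subseteq X$ we have $\rho_G(Y)\le\rho_{G[X]}(Y)+\rho_G(X)$.
- **(R3)** If $G$ has rank-width at most $k$ and $|B|\ge2$, then some $Z$ of rank at most $k$ satisfies $|B|/3\le|Z\cap B|\le2|B|/3$.

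A *$(U,W)$-cut* is a set containing $U$ and avoiding $W$. It is *optimal* if it has minimum rank. By submodularity, optimal cuts are closed under union and intersection, so there is a unique smallest one.

- **(R4)** If $Z$ is an optimal $(U,W)$-cut and $Y$ avoids $U\cup W$, then $\rho(Y\cap Z)\le\rho(Y)$ and $\rho(Y\setminus Z)\le\rho(Y)$.

Indeed, $Y\cup Z$ is a $(U,W)$-cut, so $\rho(Y\cup Z)\ge\rho(Z)$, and submodularity gives the first inequality. For the second, use the complement of $Z$.

All these statements about cuts also hold *relative to a partition $P$*, meaning that the cuts and $Y$ are required to be unions of parts.

### Pivots

A *pivot* of size $j$ is a pair $(a,b)$ of disjoint $j$-sets with $M[a,b]$ invertible. The digraph $D_{a,b}$ has an arc $u\to v$, for $u\ne v$, if
$$M[u,v]\ne M[u,b]\,M[a,b]^{-1}M[a,v].$$
The *type* of a vertex is its neighbourhood in $a\cup b$. The right-hand side depends only on the types of $u$ and $v$. A set is *closed* if no arc leaves it. The Schur complement formula gives:

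- **(R5)** An $(a,b)$-cut has rank at least $j$, with equality exactly when it is closed in $D_{a,b}$.

Any row basis and any column basis of $M[Z,V\setminus Z]$ form a pivot of size $\rho(Z)$. We call it a *pivot of $Z$*.

### Schemes and layouts

The *width of a partition* is the largest rank of a union of parts. A *scheme* for a partition is a partial order on its parts. Its width is the largest rank of the union of a down-set. The *discrete* scheme, in which all parts are incomparable, has the same width as the partition.

In a scheme of width $w$, every antichain is a difference of two down-sets, so its union has rank at most $2w$.

A *layout* is a scheme given by a sequence of levels, where a part precedes another exactly when its level is earlier. To *level* a scheme, group its parts by their number of predecessors, in increasing order. Every down-set of the resulting layout is a down-set of the scheme, so the width does not increase.

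### Cited results

1. Undirected reachability is in logspace (Reingold, JACM 2008).
2. Rooted trees, also with labels from a fixed finite set, have logspace-computable canonical forms (Lindell, STOC 1992).
3. Fix a monadic second-order (MSO) formula $\varphi(Y_1,\dots,Y_d)$. On structures of bounded treewidth, the number of solutions with prescribed sizes $|Y_1|,\dots,|Y_d|$ is computable in logspace (Elberfeld–Jakoby–Tantau, FOCS 2010).
4. MSO formulas on labelled binary trees translate effectively into deterministic bottom-up tree automata (Doner; Thatcher–Wright).
5. If $G$ has rank-width at most $k$, a rank decomposition of width at most $3k+1$ is computable in time $f(k)n^{O(1)}$ (Oum–Seymour, JCTB 2006).
6. Submodular functions can be minimized in polynomial time (Grötschel–Lovász–Schrijver).

## 3. From invariant decompositions to canonical labellings

**Lemma 4.** Let $P$ be a partition of $V$ of width at most $w$. There is an invariant partition of $V$ into a bounded number of *classes* such that:

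(a) adjacency of two vertices in different parts of $P$ depends only on their classes;

(b) twins of a part of $P$ lie in the same class.

It is computable by a logspace algorithm that does not depend on $w$.

*Proof.* We first find a bounded colouring that satisfies (a) but need not be invariant. Take a union $Y$ of parts of maximum rank, and a pivot $(a,b)$ of $Y$. Call the at most $2w$ parts meeting $a\cup b$ *special*. The colour of $v$ records its type. For each special part $A$, it also records whether $v\in A$, and the twin class of $v$ in $A$ or in $V\setminus A$.

The colours determine adjacency between a special part and its complement. Suppose $u,v$ lie in different nonspecial parts. Add the part of $u$ to $Y$ and remove the part of $v$. By maximality and (R5), the resulting set is closed. So $u\to v$ is not an arc, and the types determine $M[u,v]$.

Let $P(u)$ be the part containing $u$. Write $u\approx v$ if $u$ and $v$ have the same neighbours outside $P(u)\cup P(v)$. Call a part *rare* if it contains a colour that occurs in at most two parts. There are boundedly many rare parts.

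Whether $u\approx v$ depends only on the colours of $u,v$ and on the set of colours occurring outside $P(u)\cup P(v)$. That set depends only on which rare parts, if any, contain $u$ and $v$. Hence there are boundedly many distinct sets $\{x:x\approx u\}$.

Group the vertices $u$ by this set. Then split each group that meets exactly two parts into its two intersections with them. The resulting classes are invariant, are computable in logspace, and satisfy (b). Any two vertices in one class are related by $\approx$.

For (a), call a pair of vertices *valid* if they lie in different parts. Changing one coordinate of a valid pair within its class preserves adjacency, provided the new pair is valid. Let $(u,v)$ and $(u',v')$ be valid pairs with the same respective classes. If $(u',v)$ or $(u,v')$ is valid, two such changes connect them. Otherwise $P(u')=P(v)$ and $P(u)=P(v')$. The class of $u$ then contains a vertex $u''$ in a third part, and we use the sequence $(u,v),(u'',v),(u'',v'),(u',v')$. ∎

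A *system* of width $w$ for $G$ is a finite acyclic collection of *states*, as follows.

- Each state $t$ has a nonempty set $X_t\subseteq V$. The root state has the set $V$.
- A state with $|X_t|=1$ is terminal. Every other state has a nonempty set of *options*.
- An option specifies a partition of $X_t$ of width at most $w$ in $G$, possibly with only one part. For each part $A$ it specifies a successor state with set $A$.

The *cost* of a path is the sum of $1+\log(\text{number of options})$ over its nonterminal states.

**Proposition 5.** Suppose a system of bounded width is invariantly assigned to each graph of rank-width at most $k$.

(a) Given the system, a canonical labelling is computable in time $f(k)$ times a fixed polynomial in $n$ and the size of the system.

(b) Suppose states have $O_k(\log n)$-bit names, not necessarily unique. Suppose that from a name we can compute in logspace the state's set and a repetition-free list of its options, with their partitions and names of successors. If every path from the root has cost $O_k(\log n)$, then a canonical labelling is computable in logspace.

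*Proof.* For each option of a state $t$, apply Lemma 4 to its partition together with the extra part $V\setminus X_t$, if that is nonempty. Let $C$ bound the number of classes. We define a labelled rooted tree $T(G)$.

A *choice node* carries a pair $(t,\chi)$, where $\chi:X_t\to[C]$ is constant on the twin classes of $X_t$. The root carries the root state and $\chi\equiv1$. If $X_t=\{v\}$, the node is a leaf labelled $\chi(v)$.

Otherwise the node has one child, a *split node*, for each option and each injective numbering by $[C]$ of that option's classes meeting $X_t$. View the numbering as a map $\psi:X_t\to[C]$. The label of the split node records:

- the pairs $(\psi(u),\psi(v))$ for edges $uv$ between different parts of the option;
- the map $\psi(v)\mapsto\chi(v)$.

The map is well defined, because vertices of $X_t$ in one class are twins of $X_t$ by Lemma 4(a). For each part $A$, with successor $t_A$, the split node has a child $(t_A,\psi|_A)$. This is a legal choice node by Lemma 4(b).

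The tree $T(G)$ is invariant. Fix a total order on isomorphism types of labelled rooted trees. At each choice node keep one child with least subtree, and at each split node sort the children by their subtrees. Break ties arbitrarily. By induction, the resulting ordered labelled tree depends only on the isomorphism type of $T(G)$.

Its leaves correspond bijectively to $V$. Its labels determine whether two leaves are adjacent: compose the recorded maps upwards to their lowest common ancestor, and consult the recorded pairs there. So the left-to-right order of the leaves is a canonical labelling.

For (a), merge nodes carrying the same data. This gives an acyclic graph that is larger than the system by a bounded factor. Order tree types recursively by height, then by root label, then lexicographically by the sorted list of child types. This order is computable bottom-up on the acyclic graph in polynomial time.

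For (b), address a node by its depth, the least vertex $v$ of its set, and the concatenated indices of the children taken at choice nodes. At split nodes the path follows $v$. By the cost bound, addresses have $O_k(\log n)$ bits. An address can be checked and decoded while storing only the current state name and a bounded table for the colouring. So $T(G)$ can be output in logspace. Order subtrees by their Lindell canonical forms. Selecting, sorting and reading off the leaves then take logspace. ∎

**Expanding a layout.** We will insert layouts into systems as follows. Take a layout of a partition of $Y$, of width $w$ in $G$. An interval $I$ of levels gives a state whose set $Y_I$ is the union of those levels. Start with the interval of all levels.

The state has one option. Find the first level of $I$ at which the cumulative number of vertices reaches $|Y_I|/2$. Split $Y_I$ into the individual parts of that level, the union of the earlier levels, and the union of the later levels. Omit empty sets, and continue with the two shorter intervals.

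This option has width at most $6w$. Each shorter interval has at most half the vertices. So the path to a part $A$ costs at most
$$1+\log(|Y|/|A|).\tag{1}$$

## 4. Computing with sets of low rank

**Lemma 6.** Fix $r$. In arbitrary graphs, reachability in $D_{a,b}$ for pivots of size at most $r$ is in logspace. Given $U,W$, one can decide in logspace whether a $(U,W)$-cut of rank at most $r$ exists, and if so find the smallest optimal cut.

*Proof.* Since $M$ is symmetric, the types of $u,v$ determine whether exactly one of the arcs $u\to v$, $v\to u$ is present. In that case call the two types *opposed*. All other arcs are two-way.

Let $R$ be the set reachable from a vertex $s$. For $Q\subseteq V$, start with $s$ and all vertices reachable from $Q$ by at most three arcs. Let $R(Q)$ be the set reachable from these by two-way arcs. It is computable in logspace by Reingold's theorem.

We claim that $R=R(Q)$ for some $Q$ with $|Q|\le16^r$. For each ordered pair $(K,N)$ of opposed types with $R\cap K\neq\emptyset$, put into $Q$ a vertex $u\in R\cap K$ with the most out-neighbours in $N$. Clearly $R(Q)\subseteq R$.

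Conversely, take a path from $s$. If it has no one-way arc, it ends in $R(Q)$. Otherwise let $u'\to v$ be its last one-way arc, with $u'\in K$ and $v\in N$. Let $u$ be the vertex chosen for $(K,N)$. If $u\not\to v$, then by maximality some $v'\in N$ has $u\to v'$ and $u'\not\to v'$. This gives $u\to v'\to u'\to v$. So $v$ is within three arcs of $Q$ in either case, and the claim follows.

Thus $R$ is the intersection of those sets $R(Q)$, $|Q|\le16^r$, that are closed. This is computable in logspace.

By (R5), a $(U,W)$-cut of rank $j$ exists exactly when, for some pivot $(a,b)$ of size $j$, no vertex of $W\cup b$ is reachable from $U\cup a$. A vertex lies in the smallest optimal cut exactly when no optimal cut avoids it. ∎

**Lemma 7 (rank reduction).** Let $G$ have rank-width at most $k$, and let $\rho(X)\le r$. There is an invariant partition $\operatorname{Red}(X)$ of $X$ into boundedly many sets of rank at most $3k$. It is computable in time $f(k,r)n^{O(1)}$, and also in logspace.

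*Proof.* Suppose $j=\rho(X)>3k$. It suffices to partition $X$ invariantly into boundedly many sets of rank less than $j$, and to iterate at most $r$ times.

Let $N$ be the set of twin classes of $V\setminus X$. A *completion* is a graph on $X\cup N$ that agrees with $G$ on $X$, joins each class to its neighbours in $X$, and has arbitrary edges inside $N$. There are boundedly many completions. Subsets of $X$ have the same rank in each of them as in $G$.

For each completion and each $U\subseteq N$, take the smallest optimal $(U,N\setminus U)$-cut, provided its rank is at most $k$. Partition $X$ according to membership in all these cuts. This partition is invariant and has boundedly many cells. It is computable by submodular minimization or by Lemma 6.

One completion is isomorphic to an induced subgraph of $G$. In it, let $b\subseteq N$ be a column basis of the $X\times N$ adjacency matrix, so $|b|=j$. By (R3), one of our cuts $Z$ in this completion has at most $2j/3$ elements of $b$ on each side.

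The columns of the cut matrix of $X\cap Z$ are spanned by the columns outside $Z$ and those in $b\cap Z$. Hence
$$\rho(X\cap Z)\le k+2j/3<j,$$
and likewise $\rho(X\setminus Z)<j$. Every cell arises from one of these two sets by intersecting with further cuts or their complements. By (R4), this does not increase the rank. ∎

There can be exponentially many sets of low rank, so the logspace algorithm needs a subfamily with short names. A *basic set* is a strong component of some $D_{a,b}$, or the set reachable from one vertex in it. A set is *$q$-simple* if it is a Boolean combination of at most $q$ basic sets with pivots of size at most $q$. This includes $V$.

A $q$-simple set has a name of $O_q(\log n)$ bits, which can be decoded in logspace by Lemma 6. Given the set, we can find a name by trying all names.

**Lemma 8 (short names).** Let $\rho(X)\le r$. There is an invariant, logspace-computable partition $\operatorname{Sim}(X)$ of $X$ into $q$-simple sets. Both $q$ and the width of the partition are bounded in terms of $r$.

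*Proof.* Let $j=\rho(X)$, and fix a column basis $b$ of $M[X,V\setminus X]$. Call a subset of $X$ *light* if it contains less than half of every twin class of $X$. Call $K$ *removable* if it is nonempty, light, and $\rho(X\setminus K)=j$. Let $\mathcal K$ be the family of minimal removable sets.

For a row basis $a$, the set $X$ is closed in $D_{a,b}$. A *source* is a strong component inside $X$ that receives no arc from the rest of $X$. By (R5), a nonempty light set avoiding $a$ is removable exactly when it receives no arc from the rest of $X$. Therefore the members of $\mathcal K$ avoiding $a$ are exactly the light sources avoiding $a$.

Two light sets together miss a vertex of every twin class, so they avoid a common row basis. It follows that the members of $\mathcal K$ are pairwise disjoint basic sets, and that they can be listed in logspace. Let $\operatorname{Sim}(X)$ consist of these sets and of $X_0=X\setminus\bigcup\mathcal K$, if that is nonempty.

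Fix $a$. Removing any union of members avoiding $a$ from $X$ leaves a set of rank $j$. So such a union has rank at most $2j$. At most $j$ members meet $a$, and each has rank at most $2j$. Hence the width is at most $2j(j+1)+j$.

It remains to show that $X_0$ is simple. Let $S$ be the union of the sources. Let $Q\subseteq S$ contain one vertex of each type occurring in $S$.

Consider an arc $u\to v$ with $u\in S$ and $v\in X\setminus S$. It is one-way, so the two types are opposed. The vertex $u'\in Q$ with the type of $u$ receives no arc from $v$, so $u'\to v$. Since all of $X$ is reachable from $S$, the set $X\setminus S$ equals the set reachable from $Q$, minus the strong components meeting $Q$.

To obtain $X_0$ from $X\setminus S$, add the at most $2^{j+1}+j$ sources that are not light or that meet $a$. Then remove the at most $j$ members of $\mathcal K$ that meet $a$. ∎

**Lemma 9.** For graphs of rank-width at most $k$, a rank decomposition of bounded width is computable in logspace.

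*Proof.* Start with $V$. Given $X$ with $|X|\ge2$, compute $\operatorname{Red}(X)$, split the least vertex off each piece, and apply $\operatorname{Sim}$ to every resulting nonempty set. Recurse on the parts.

The map $\operatorname{Sim}$ is only applied to sets of rank at most $3k+1$. So all sets in the recursion have bounded rank and are $q$-simple for one bounded $q$. Each step partitions a set into proper subsets, with bounded width.

For every vertex $v$ and every $i\le n$, we can find the $i$th set containing $v$ while storing only the current name. We can therefore output the recursion tree in logspace. Make it binary by ordering the children of each node by their least vertices and taking prefix unions. ∎

Below, MSO formulas on graphs quantify over vertices and vertex sets, and may use given vertex sets as predicates. For fixed $j$, the condition $\rho(Y)=j$ is expressible, using invertible submatrices.

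**Lemma 10.** Let $G$ have rank-width at most $k$.

(a) Given an MSO formula $\varphi(Y_1,\dots,Y_d)$ and prescribed sizes $|Y_i|$, we can count the solutions and find one if there is one. This can be done in time $f(k,\varphi)n^{O(d+1)}$, and also in logspace for fixed $k,\varphi$.

(b) Let $\varphi(x,y;z_1,\dots,z_p)$ be an MSO formula, and fix a set of $t$ vertices. As $\bar z$ varies, the relations defined by $\varphi$ have $O_{k,\varphi}((t+1)^p)$ distinct restrictions to that set.

*Proof.* Compute a decomposition of bounded width, by Oum–Seymour or by Lemma 9. Number the twin classes of the set at each node. Label each inner node with the adjacency table between its children's classes, and with the maps from their classes to its own. Label the leaves with the given predicates. Adjacency in $G$ is MSO-definable in this tree, so $\varphi$ translates into a deterministic tree automaton.

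(a) A *target* at a node is an automaton state together with $d$ cardinalities. Dynamic programming counts the assignments realizing each target within the stated time. In logspace, apply the Elberfeld–Jakoby–Tantau theorem to the subtree at the node.

To find a solution, give the root its first realizable accepting target with the prescribed sizes. Give the children of each node the first pair of realizable targets that combine to the node's target. The target of a leaf determines its membership in each $Y_i$. It is found by walking down from the root while storing only the current target.

(b) Delete the $t$ leaves and their pairwise lowest common ancestors. This leaves $O(t+1)$ components, each with at most one deleted node directly below it. Each component computes a state, or a map from states to states. This does not depend on the choice of $x,y$ among the $t$ leaves.

So the restricted relation is determined by the component or deleted leaf containing each $z_i$, together with the states or maps computed by the at most $p$ components containing parameters. ∎

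## 5. Invariant balanced partitions

**Proposition 11.** There are absolute constants $\gamma>0$, $N_0$, $c_0$, and computable $w=w(k)\ge8k$ and $\delta=\delta(k)>0$, with the following property. To every graph $H$ with $m\ge2$ vertices and rank-width at most $k$, one can invariantly assign

- a nonempty set $\Pi(H)$ of partitions of $V(H)$, and
- for each $P\in\Pi(H)$, a nonempty set $\Sigma(P)$ of at most $m^{c_0}$ schemes for $P$, of width at most $w$,

such that one of the following holds:

(i) $|\Pi(H)|=1$ and every part has at most $(1-\delta)m$ vertices;

(ii) $|\Pi(H)|\le N_0$ and every part has at most $(1-\gamma)m$ vertices.

These objects are computable in time $f(k)m^{O(1)}$, and also in logspace.

The proof occupies this section. Here $V=V(H)$, $\rho=\rho_H$, and $\mu(Y)=|Y|/m$ is the *measure* of $Y$. The *distance* of $Y$ and $Z$ is $\mu(Y\triangle Z)$. A set is *$\alpha$-balanced* if its measure lies in $[\alpha,1-\alpha]$. Fix the absolute constants
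$$\varepsilon=\tfrac1{200},\qquad\gamma=\varepsilon^3/2,\qquad\eta=\gamma^8/4,\qquad\theta=(\gamma^2/25)^2,\qquad N_0=2/\gamma^4.$$

**Packing bound.** Among $p\ge2/\alpha$ events of probability at least $\alpha$, some two have an intersection of probability at least $\alpha^2/2$.

To see this, let $\sigma\ge p\alpha\ge2$ be the sum of the probabilities. By Cauchy–Schwarz, the intersection probabilities of ordered pairs of distinct events sum to at least $\sigma^2-\sigma\ge\sigma^2/2\ge p^2\alpha^2/2$.

Put $\alpha_0=1/3$ and $\alpha_{i+1}=\eta\alpha_i^2$. Let $\ell_i$ be the least rank of an $\alpha_i$-balanced set. By (R3), $k\ge\ell_0\ge\ell_1\ge\dots\ge0$. So there is a least $i\le k$ with $\ell_i=\ell_{i+1}$. Call this common value $\ell$, and call a set *tight* if it has rank $\ell$.

### 5.1 The case $i>0$

Here $\ell<\ell_0$. Let $s$ be the largest measure at most $1/2$ of a tight set. Then $\alpha_i\le s<1/3$.

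Let $Y\ne Z$ be tight sets of measure $s$, and suppose $\mu(Y\cap Z)\ge\alpha_{i+1}$. Then $Y\cap Z$ and $Y\cup Z$ are $\alpha_{i+1}$-balanced, so both are tight by submodularity. But $s<\mu(Y\cup Z)\le2s<1-s$, so $Y\cup Z$ or its complement contradicts the choice of $s$.

By the packing bound, there are therefore fewer than $2/\alpha_i$ tight sets of measure $s$. Let $P$ be the partition according to membership in them. It has bounded width, and its parts have measure at most $1-\alpha_k$. Take $\Pi(H)=\{P\}$ with the discrete scheme. This gives (i) with $\delta=\alpha_k$.

### 5.2 Flowers

From now on $\ell=\ell_0=\ell_1$. Call a set *large* if it has measure at least $\eta$. Every $\eta$-balanced set has rank at least $\ell$, so submodularity gives:

**(U)** If $Y,Z$ are tight, and $Y\cap Z$ and $V\setminus(Y\cup Z)$ are large, then $Y\cap Z$ and $Y\cup Z$ are tight.

A *flower* $S$ is an ordered pair $(Y,Z)$ of tight sets whose four *petals*
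$$S_0=Y\cap Z,\quad S_1=Y\setminus Z,\quad S_2=V\setminus(Y\cup Z),\quad S_3=Z\setminus Y$$
all have measure at least $\gamma$. Petal indices are taken modulo 4. All sets $S_i\cup S_{i+1}$ are tight, and by (U) so are all petals. Put
$$O_i=S_{i+1}\cup S_{i+2},\qquad\Lambda_i=\{D\subseteq S_i: S_{i-1}\cup D\text{ is tight}\}.$$
The family $\Lambda_i$ contains $\emptyset$ and $S_i$. By (U), it is closed under union and intersection. Its members have rank at most $2\ell$.

Define a partition $P_S$: two vertices share a part if they lie in the same petal $S_i$ and no member of $\Lambda_i$ separates them.

The *scheme of $S$* puts the petals in the order $S_0,S_1,S_2,S_3$. Within $S_i$, it puts $A\preceq B$ if every member of $\Lambda_i$ containing $B$ contains $A$. Its down-sets have the form $S_0\cup\dots\cup S_{i-1}\cup D$ with $D\in\Lambda_i$. So its width is at most $5\ell$.

We need two facts about a tight set $T$.

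**(F1)** If $T\cap S_{i-1}$ and $O_i\setminus T$ are large, then $T\cap S_i\in\Lambda_i$.

Indeed, $T\cup S_{i-1}$ is tight by (U). By (U) again, so is its intersection with $S_{i-1}\cup S_i$.

**(F2)** If $T$ and $V\setminus T$ each have measure at least $2\eta$ outside $S_i$, then $T\cap S_i$ or $S_i\setminus T$ belongs to $\Lambda_i$.

Indeed, $S_{i-1}$ and $O_i$ also have measure at least $2\eta$. So if $T\cap S_{i-1}$ or $O_i\setminus T$ is not large, then both $S_{i-1}\setminus T$ and $O_i\cap T$ are large. Thus (F1) applies to $T$ or to its complement.

**Claim A.** As $S$ ranges over all flowers, there are fewer than $N_0$ distinct partitions $P_S$.

*Proof.* Apply the packing bound to the sets $S_0\times S_1\times S_2\times S_3\subseteq V^4$. Among any $N_0$ flowers there are two, $S$ and $S'$, with
$$\mu(S_j\cap S'_j)\ge\gamma^8/2=2\eta\quad\text{for all }j.$$
We show that $P_S=P_{S'}$. By symmetry, it suffices to take $u,v\in S_i$ that are separated by $P_{S'}$, and to show that $\Lambda_i$ separates them.

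By (F2), it is enough to find a tight set $T$ separating $u$ from $v$ such that $T$ and its complement each contain a petal of $S'$ with index different from $i$.

If $u,v$ lie in different petals of $S'$, take whichever of $S'_0\cup S'_1$ and $S'_1\cup S'_2$ separates them.

Otherwise $u,v\in S'_j$ are separated by some $D\in\Lambda'_j$. If $i\ne j-1$, take $T=S'_{j-1}\cup D$. If $i=j-1$, take $T=S'_{j-2}\cup S'_{j-1}\cup D$, which is tight by (U) and avoids $S'_{j+1}$. ∎

Call three tight sets *independent* if all eight cells of their Venn diagram have measure at least $\gamma$.

**Claim B.** If $Y,Z,T$ are independent and $S=(Y,Z)$, then $P_S$ has width at most $8\ell$.

*Proof.* Let $D\in\Lambda_i$. Both $T$ and its complement have a large intersection with every petal. By (U), the following sets are tight, in turn:
$$T\setminus S_i,\qquad T\cup S_i,\qquad (T\setminus S_i)\cup(S_{i-1}\cup D),\qquad (T\setminus S_i)\cup D.$$
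The fourth is the intersection of the second and the third. Applying (F1) to its complement gives $S_i\setminus D\in\Lambda_i$.

So $\Lambda_i$ is a Boolean algebra, and it contains every union of parts inside $S_i$. Each of the four petals therefore contributes at most $2\ell$ to the rank of a union of parts. ∎

If an independent triple exists, let $\Pi(H)$ consist of the partitions $P_{(Y,Z)}$ over all independent triples $(Y,Z,T)$. Give each the discrete scheme. Claims A and B give (ii).

### 5.3 No independent triple

We first construct an invariant family of balanced tight sets whose size is polynomial with an absolute exponent.

**Rounding.** Suppose $B$ is within distance $1/100$ of a $1/4$-balanced tight set. Let $Y,Z$ be two tight sets nearest to $B$. Then (U) applies to them, and
$$|(Y\cap Z)\triangle B|+|(Y\cup Z)\triangle B|=|Y\triangle B|+|Z\triangle B|.$$
So $Y\cap Z$ is also a nearest tight set. Hence there is a unique smallest nearest tight set, which we denote by $B^*$.

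Let $\mathcal M\neq\emptyset$ be the family of $1/3$-balanced tight sets. Let $\mathcal M(U,W)$ be the subfamily of $(U,W)$-cuts. When it is nonempty, let $B(U,W)$ be the set of vertices lying in more than half of its members.

**Claim C.** For some $U,W$ with $|U|+|W|\le1/\theta$, the set $B(U,W)$ is within distance $1/100$ of a member of $\mathcal M$.

*Proof.* Draw $Y$ uniformly from $\mathcal M(U,W)$. Let $\xi_v$ be the indicator of $v\in Y$, and let $p_v=\mathbb E\xi_v$. Put
$$\Phi=\frac1m\sum_v p_v(1-p_v),\qquad\Psi=\frac1{m^2}\sum_{u,v}\operatorname{Cov}(\xi_u,\xi_v)^2.$$
Start with $U=W=\emptyset$. If $\Psi>\theta$, choose $u$ with $\frac1m\sum_v\operatorname{Cov}(\xi_u,\xi_v)^2>\theta$. Since $\xi_u$ is binary and not constant,
$$\mathbb E\operatorname{Var}(\xi_v\mid\xi_u)=\operatorname{Var}\xi_v-\frac{\operatorname{Cov}(\xi_u,\xi_v)^2}{\operatorname{Var}\xi_u}\le\operatorname{Var}\xi_v-4\operatorname{Cov}(\xi_u,\xi_v)^2.$$
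So adding $u$ to one of $U,W$ lowers $\Phi$ by more than $4\theta$. As $0\le\Phi\le1/4$, we reach $\Psi\le\theta$ within $1/\theta$ steps.

Suppose that now $\Phi>\varepsilon$. Draw three members of $\mathcal M(U,W)$ independently at random, and fix one cell of their Venn diagram. Its expected measure is at least
$$\frac1m\sum_v\bigl(p_v(1-p_v)\bigr)^3\ge\Phi^3>2\gamma.$$

Consider the events that $u$ lies in the cell and that $v$ lies in the cell. Their covariance is a difference of two products of three numbers in $[0,1]$, and corresponding factors differ by $|\operatorname{Cov}(\xi_u,\xi_v)|$. So it is at most $3|\operatorname{Cov}(\xi_u,\xi_v)|$. Hence the measure of the cell has variance at most $3\sqrt\theta$.

By Chebyshev's inequality, the cell has measure less than $\gamma$ with probability at most $3\sqrt\theta/\gamma^2=3/25<1/8$. A union bound over the eight cells yields an independent triple, a contradiction.

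Thus $\Phi\le\varepsilon$. The expected distance from $Y$ to $B(U,W)$ is $\frac1m\sum_v\min(p_v,1-p_v)\le2\Phi\le1/100$. ∎

Collect $B(U,W)^*$ and its complement for *all* pairs $(U,W)$ satisfying Claim C. Let $\mathcal F$ consist of the collected sets of minimum size. This family is invariant and nonempty, and $|\mathcal F|\le2(2m+1)^{1/\theta}$. Its members have a common measure $s\in[0.31,0.5]$.

**Suppose two members of $\mathcal F$ form a flower.** Let $\Pi(H)$ consist of the partitions $P_S$ for all flowers $S\in\mathcal F^2$. Let $\Sigma(P)$ consist of the schemes of those $S\in\mathcal F^2$ with $P_S=P$. Claim A gives (ii), and $|\Sigma(P)|\le|\mathcal F|^2\le m^{c_0}$ for an absolute constant $c_0$.

**Suppose no two members form a flower.** For $Y,Z\in\mathcal F$ we have $\mu(Y\setminus Z)=\mu(Z\setminus Y)$ and $\mu(V\setminus(Y\cup Z))\ge\mu(Y\cap Z)$. Hence
$$\mu(Y\triangle Z)<2\gamma\quad\text{or}\quad\mu(Y\cap Z)<\gamma.$$
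The first alternative is an equivalence relation, because members at distance less than $4\gamma$ cannot satisfy the second. By the packing bound, it has at most six classes.

For each class, let $B$ be the set of vertices lying in more than half of its members. This set minimizes the average distance to the members, so it is within $2\gamma$ of one of them. Thus $B^*$ is defined, and it is $1/4$-balanced. Let $\Pi(H)$ consist of the resulting partitions $\{B^*,V\setminus B^*\}$, with discrete schemes. Again (ii) holds.

### 5.4 Computation

All the definitions above are invariant. We implement them by Lemma 10(a), using at most eight free set variables and trying all vectors of sizes.

- The numbers $\ell_i$ and $s$ need one free set.
- The boundedly many sets of §5.1 are found one at a time. Earlier sets are supplied as predicates and excluded.
- The partitions from independent triples are also found one at a time. The eight cells are the free sets, and earlier flowers are supplied as predicates. The formula says that the new partition differs from the earlier ones. This is possible because $P_S$ is MSO-definable from the petals.
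- The sets $B(U,W)$ are found by counting.
- To find $B^*$, use $Y\triangle B$ as the free set and minimize its size. Then test, for each vertex, whether some minimizer $Y$ avoids it.
- The partition and scheme of a given flower are found by MSO queries on pairs of vertices.

The remaining operations act on explicit lists whose length is polynomial with an absolute exponent. This gives time $f(k)m^{O(1)}$. For fixed $k$, the procedure is a composition of constantly many logspace functions. Proposition 11 is proved. ∎

Each $P\in\Pi(H)$ is MSO-definable from boundedly many sets that this procedure computes. So by Lemma 10(a), smallest optimal cuts of bounded rank relative to $P$ are also computable in logspace.

## 6. Proof of Theorem 2

Build a system in rounds, starting with $X=V$ and stopping at singletons. A round starting at $X$ has three steps.

1. Split $X$ into $\operatorname{Red}(X)$.
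2. For a piece $X'$, the options are the pairs $P\in\Pi(G[X'])$, $\sigma\in\Sigma(P)$.
3. Level $\sigma$ and expand the resulting layout. Each part $A\in P$ starts a new round.

The state that starts a round is identified by its set alone. In particular, it does not record the scheme through which it was reached.

Since $\rho_G(X')\le3k$, the layouts have width at most $w+3k$ in $G$, by (R2). Every round starts at a set of rank at most $2w+3k$. So the system has bounded width, and it is invariant.

To bound its size, fix a vertex $v$. The sequence of starting sets containing $v$ is determined by the choices of $P$. It has length at most $n$. A round with more than one choice of $P$ has at most $N_0$ choices, and it shrinks the set by a factor of at most $1-\gamma$. So the number of sequences is at most
$$N_0^{\,\log n/\log(1/(1-\gamma))}=n^{O(1)},$$
with an absolute exponent.

Each starting set contributes $n^{O(1)}$ further states and options. By Lemma 7 and Proposition 11, the system can be built in time $f(k)n^{O(1)}$. Proposition 5(a) completes the proof. ∎

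## 7. Proof of Theorem 1

In the preceding system, choosing a scheme may cost $\Theta(\log m)$ in every round. We replace that choice by a sequence of smaller ones.

### 7.1 Schemes with few restrictions

**Lemma 12.** For each $P\in\Pi(H)$ there is an invariant, nonempty, logspace-computable set $\Sigma'(P)$ of schemes of width at most $w$ with the following property. On any set of $t$ parts, these schemes have $O_k((t+1)^{16k})$ distinct restrictions.

*Proof.* In the cases where Section 5 assigned the discrete scheme, use it again. In the remaining case, $P=P_S$ for a flower $S$. All cuts in this proof are relative to $P$.

For each $i\in\{0,1,2,3\}$, choose a pivot $(a_i,b_i)$ of size $\ell$. Also choose sets $U_i,W_i$ of size at most $\ell$ such that the optimal $(U_i,W_i)$-cuts have rank $\ell$.

Call a part *$i$-isolated* if the optimal $(U_i,W_i)$-cuts separate it from every other part. Let $T_i$ be the union of all $(a_i,b_i)$-cuts of rank $\ell$ that consist of $i$-isolated parts. By (R5), $\rho(T_i)\le\ell$.

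Keep the choices for which $T_0\cup\dots\cup T_3=V(H)$. For such a choice, let $i(A)$ be the least $i$ with $A\subseteq T_i$. Put $A\preceq B$ if either

- $i(A)<i(B)$, or
- $i(A)=i(B)=i$ and every optimal $(U_i,W_i)$-cut containing $B$ contains $A$.

This is a partial order, since parts in $T_i$ are $i$-isolated. Optimal cuts are closed under union and intersection, so each nonempty down-set has the form
$$T_0\cup\dots\cup T_{i-1}\cup(T_i\cap Z),$$
where $Z$ is an optimal $(U_i,W_i)$-cut or is $V(H)$. Thus the width is at most $5\ell$. Let $\Sigma'(P)$ be the set of all these schemes. It is defined invariantly from $H$ and $P$.

With the petals of one fixed flower for $P$ as predicates, one MSO formula defines all these schemes from $16\ell$ vertex parameters. Lemma 10(a) gives computability. Lemma 10(b), applied to one vertex from each of the $t$ parts, gives the bound on restrictions.

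It remains to show that some choice is kept. Let $g(U,W)$ be the rank of an optimal $(U,W)$-cut. Then $g(S_{i-1},S_{i+1})=\ell$, since all such cuts are $\eta$-balanced and $S_{i-1}$ is one of them.

In each argument, $g$ is integer-valued, monotone and submodular, and it vanishes on the empty set. Greedy selection, first in one argument and then in the other, therefore gives $U_i\subseteq S_{i-1}$ and $W_i\subseteq S_{i+1}$ of size at most $\ell$ with $g(U_i,W_i)=\ell$.

All sets $S_{i-1}\cup D$ with $D\in\Lambda_i$ are now optimal $(U_i,W_i)$-cuts. So every part inside $S_i$ is $i$-isolated. Taking $(a_i,b_i)$ to be a pivot of $S_i$ gives $S_i\subseteq T_i$, and this choice is kept. ∎

### 7.2 Separating the parts in stages

Fix $H=G[X']$ with $\rho_G(X')\le3k$ and $m=|X'|\ge2$, and fix $P\in\Pi(H)$. In this subsection ranks are taken in $H$, and cuts are relative to $P$. Put
$$\mathcal A_j=\{A\in P:|A|\ge m/2^{2^j}\},\qquad j=0,\dots,J,$$
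where $J$ is least with $2^{2^J}\ge m$. These families increase with $j$, we have $|\mathcal A_j|\le2^{2^j}$, and $\mathcal A_J=P$.

At *stage $j$*, the options are the distinct restrictions $\tau_j$ of members of $\Sigma'(P)$ to $\mathcal A_j$. By Lemma 12, this choice costs $O_k(2^j)$. Choices at different stages need not be consistent.

We turn $\tau_j$ into a layout on all of $X'$. If $\mathcal A_j=\emptyset$, the layout has the single part $X'$, which we call a *gap*. Otherwise, level $\tau_j$ to obtain $L_1,\dots,L_p$. We also write $L_i$ for the union of that level. For $0<i<p$, let $Z_i$ be the smallest optimal
$$(L_1\cup\dots\cup L_i,\ L_{i+1}\cup\dots\cup L_p)\text{-cut}.$$
Put $Z_0=\emptyset$ and $Z_p=X'$. These are optimal for the corresponding constraints as well. We have three facts.

- $\rho(Z_i)\le w$. Indeed, in a scheme that restricts to $\tau_j$, the down-closure of $L_1\cup\dots\cup L_i$ is a feasible cut.
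- $Z_i\subseteq Z_{i+1}$. This is trivial for $i=0$. For $i>0$, the intersection of the two sets is feasible for $i$ and their union is feasible for $i+1$. By submodularity both are optimal, and $Z_i$ is the smallest optimal cut.
- Any union of parts in $L_i$ has rank at most $2w$, because $L_i$ is an antichain of a scheme of width at most $w$.

Define the gaps $N_i=Z_i\setminus(Z_{i-1}\cup L_i)$. After omitting empty gaps,
$$L_1,\ \{N_1\},\ L_2,\ \{N_2\},\ \dots,\ L_p,\ \{N_p\}$$
is a layout of width at most $3w$. Each gap has rank at most $4w$.

Stage $j$ acts on a current set $R_j$, starting from $R_0=X'$. After choosing $\tau_j$, intersect its layout with $R_j$, omit empty sets, and expand the result. Each resulting piece is of one of two kinds:

- a part in $\mathcal A_j$, which leaves the stages;
- a set $R_{j+1}=R_j\cap N$ for a gap $N$, which enters stage $j+1$.

All these sets are unions of parts of $P$. At stage $J$ there are no gaps.

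**The ranks do not accumulate.** Write $R_{j+1}=N^{(j)}\cap\dots\cap N^{(0)}$, where $N^{(h)}$ is a gap of stage $h$. The set $N^{(j)}$ avoids all parts in $\mathcal A_h$ for every $h\le j$. For a subset of $N^{(j)}$, intersecting with $N^{(h)}$ therefore amounts to intersecting with one optimal cut of stage $h$ and subtracting another. (If $\mathcal A_h=\emptyset$, it changes nothing.) By (R4), neither operation increases the rank. Hence
$$\rho(R_{j+1})\le\rho(N^{(j)})\le4w.$$
So every layout that we expand has width at most $7w$ in $H$, and at most $7w+3k$ in $G$.

**The cost of reaching a part.** A part $A\in P$ leaves at the first stage $j$ with $A\in\mathcal A_j$. If $j\ge1$, then $2^{j-1}<\log(m/|A|)$. The choices of $\tau_0,\dots,\tau_j$ cost $O_k(2^j)$ in total. By (1), the costs of the expansions telescope to at most $j+1+\log(m/|A|)$. So the total cost is
$$O_k\bigl(1+\log(m/|A|)\bigr).\tag{2}$$

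### 7.3 The system

Start with $X=V$ and stop at singletons. A round now has four steps.

1. Split $X$ into $\operatorname{Red}(X)$.
2. For a piece $X'$, choose $P\in\Pi(G[X'])$.
3. Separate the parts of $P$ as in §7.2.
4. Split each part $A$ into $\operatorname{Sim}(A)$, computed in $G$. Each resulting set starts a new round.

Step 4 is applied to sets of rank at most $2w+3k$. So every round starts at a set that has bounded rank and is $q$-simple, for a single $q=q(k)$. The system is invariant and has bounded width. We check the remaining hypotheses of Proposition 5(b).

**Cost.** Each round shrinks the set by a factor of at most $1-\min(\delta,\gamma)$. So a path has $O_k(\log n)$ rounds. Steps 1, 2 and 4 have constant cost. The logarithms in (2) telescope, since the next round starts at a subset of $A$. Thus every path costs $O_k(\log n)$.

**Names.** Name a state inside a round by:

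- a name of the simple set $X$ that started the round;
- one vertex $v$ of the current set;
- the current step, stage and interval of levels;
- the indices of $P$ and of the restrictions $\tau_0,\dots,\tau_j$ chosen so far, in their repetition-free lists.

The indices of the restrictions take $\sum_{h\le J}O_k(2^h)=O_k(\log n)$ bits. So the whole name has $O_k(\log n)$ bits.

From a name we compute $X$, $X'$ and $P$ in logspace. The layout of stage $h$ on $X'$ depends only on $H$, $P$, $h$ and $\tau_h$. It is computable in logspace by Lemma 12 and the remark at the end of Section 5.

A vertex lies in $R_j$ exactly when it shares a gap with $v$ at every stage $h<j$. These tests do not call one another, so they run one after another in the same space. Hence the current set, its options and their partitions are computable in logspace. In step 4, we find a fresh name for each simple set and discard the data of the finished round.

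Proposition 5(b) now proves Theorem 1. ∎

## 8. Proof of Corollary 3

Isomorphism is decided by comparing canonical forms. Tree isomorphism, with trees given by their edges, is $\mathsf L$-hard (Jenner–Köbler–McKenzie–Torán, JCSS 2003), and trees have rank-width at most 1. So Theorem 1 gives $\mathsf L$-completeness.

The bound on the rank-width need not be promised, since it can be checked in logspace. On an arbitrary graph, the procedure of Lemma 9 can fail only when a step of Lemma 7 fails to lower the rank. This is detectable, and it implies that the rank-width exceeds $k$. Otherwise we obtain a decomposition of bounded width. Rank-width at most $k$ is definable in MSO with parity predicates (Courcelle–Oum, JCTB 2007). Such a sentence also translates into a tree automaton on the decomposition, which we evaluate as in Lemma 10.

Finally, rank-width is at most clique-width (Oum–Seymour). So Theorem 2 gives fixed-parameter tractability for both parameters. ∎
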